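\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}\newcommand{\s}{\sigma}\newcommand{\ii}{{\rm i}}
\newcommand{\jj}{\mathtt j}\newcommand{\ty}{\mathtt t}\newcommand{\dd}{\mathfrak d}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\cF}{\mathcal F}\newcommand{\cO}{\mathcal O}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cC}{\mathcal C}\newcommand{\cJ}{\mathcal J}

\begin{document}
\title[Reducible tori for the NLS without symmetries]{Reducible quasi-periodic solutions for the resonant Non Linear Schr\"odinger equation without symmetries}
\author{Claude}
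\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct reducible quasi-periodic solutions of the completely resonant NLS on $\T^d$, in every dimension and degree, under an arbitrary analytic Hamiltonian perturbation of higher order. Neither momentum nor mass has to be conserved. The amplitudes fill a set of asymptotically full measure, and the excited sites satisfy one explicit condition on their distances. The reduction may double the periods, and an example shows that this cannot be avoided.
MSC: 37K55, 35Q55.
\end{abstract}
\maketitle

\section{Introduction}
We study small quasi-periodic solutions of the completely resonant equation
\begin{equation}\label{NLS}
\ii u_t-\Delta u=\mathtt k|u|^{2q}u+\partial_{\bar u}G(x,u,\bar u),\qquad x\in\T^d .
\end{equation}
The integers $d,q\ge1$ are arbitrary, $\mathtt k=\pm1$, and $G=O(|u|^{2q+3})$ is any real valued analytic function near $\T^d\times\{0\}$. We require neither translation invariance nor gauge invariance.

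Fix $n\ge2$ \emph{tangential sites} $S=\{\jj_1,\dots,\jj_n\}\subset\Z^d$ and put $\jj^{(2)}=(|\jj_i|^2)_i$. For $\xi\in\R^n_+$ let $P(\phi)=\sum_i\sqrt{\xi_i}e^{\ii\phi_i}$, and let $A_r(\xi)$ be the mean of $|P|^{2r}$ on $\T^n$. We look for solutions near $\e U_*(\omega t,x)$, where
\begin{equation}\label{freq}
U_*(\theta,x)=\sum_i\sqrt{\xi_i}\,e^{\ii(\theta_i+\jj_i\cdot x)},\quad
\omega=\jj^{(2)}+\mu\varpi(\xi),\quad \mu=-\mathtt k\e^{2q},\quad \varpi=\frac{\nabla A_{q+1}}{q+1}.
\end{equation}
Resonant sets of sites can pass their energy to other modes \cite{CKSTT}, so we impose a condition on $S$.

\begin{definition}\label{gen}
The set $S$ is \emph{generic} if $\sum_{i<l}m_{il}|\jj_i-\jj_l|^2\ne0$ for all integers $m_{il}$ with $0<\max|m_{il}|\le(5nq)^{n+4}$.
\end{definition}
The polynomials $|\jj_i-\jj_l|^2$ are linearly independent, so this excludes finitely many quadrics in $\Z^{nd}$.

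Let $\ell^{a,p}$ be the space with norm $(\sum e^{2a|k|}\langle k\rangle^{2p}|u_k|^2)^{1/2}$. We use reducibility in the sense of Floquet.

\begin{definition}\label{red}
A torus of solutions $\e U(\theta+\omega t,x)$ is \emph{reducible} if a substitution $v=\Phi(\theta+\omega t)z$ makes the linearized equation autonomous, with the following properties. The maps $\Phi(\theta)$ are real linear symplectic isomorphisms of $\ell^{a,p}$, for small $a\ge0$ and all $p$. They are analytic and $4\pi$-periodic in each $\theta_i$. The autonomous system is the direct sum of a finite dimensional Hamiltonian system and of oscillators $\dot z_k=\ii\Omega_kz_k$, with $\Omega_k$ real and $\Omega_k-|k|^2$ bounded. If $\Phi$ can be taken $2\pi$-periodic, the torus is reducible \emph{without doubling}.
\end{definition}

\begin{theorem}\label{main}
Let $S$ be generic. There are $s>0$ and compact sets $\cO_\e\subset[\frac12,\frac32]^n$, whose measure tends to $1$ as $\e\to0$, with the following property. For $\xi\in\cO_\e$ the vector $\omega$ in \eqref{freq} is rationally independent, and \eqref{NLS} has a reducible torus of solutions $\e U(\theta+\omega t,x)$. The function $U$ is analytic on $\T^{n+d}$, and $|U-U_*|\le\sqrt\e$ on the complex strip of width $s$.

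If $G$ depends only on $|u|^2$, the torus is reducible without doubling.
\end{theorem}

The last statement is false for general $G$.

\begin{theorem}\label{sharp}
Let $d=q=2$, $S=\{(1,0),(-1,0)\}$ and $G=\frac{\mathtt k}4\cos(2x_2)|u|^8$. For $\xi$ near $(1,1)$ and small $\e$, the tori constructed in Theorem \ref{main} are not reducible without doubling.
\end{theorem}

For $G=G(|u|^2)$, M.~Procesi and C.~Procesi \cite{PP3} obtained reducible tori for sites outside an algebraic hypersurface and for a set of amplitudes of positive relative measure. Their proof builds on \cite{PP1,PP2} and uses the conservation of mass and momentum, both to verify the Melnikov conditions and to count them. Wang \cite{W} allows $x$-dependent, gauge invariant polynomial perturbations. She proves existence of Gevrey solutions, without reducibility, and for $q>1$ she assumes $n>C_qd$. In dimension two there are KAM results by Geng, Xu and You \cite{GXY}, by Zhang and Si \cite{ZS} and, with $x$-dependence, by Geng and Xue \cite{GX}. In any dimension, reducibility without momentum conservation was proved for the NLS with external parameters in \cite{EK}, and for the beam equation in \cite{EGK}.

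Three difficulties appear when the symmetries are dropped. First, the perturbation may force any block of the normal form, so all normal blocks must be shown to be invertible, for all $n,q,d$. This is done in \S\ref{kernel}. Second, the blocks grow during the iteration, and they interact with a finite block that is not self-adjoint. We control this interaction with a theorem of Parusi\'nski and Rainer \cite{PR} on roots of polynomials, the only non-standard result that we quote. Third, resonances with half-integer combinations of the frequencies occur. They cause the doubling.

The graph of resonances and the phase shifts come from \cite{PP1,PP3}, and the clusters from Bourgain \cite{B}. The function $\dd$ of \S\ref{setting} is a compact way to encode the T\"oplitz--Lipschitz property of \cite{EK} and the cuts of \cite{PX}. We use counterterms as in \cite{M}, and we remove all non-resonant terms of a given scale by one fixed point argument, as in \cite{HY}. We do not claim that Definition \ref{gen} is the weakest possible condition. Nor do we claim linear stability: the tori of Theorem \ref{sharp} are unstable.

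\section{The Hamiltonian formalism}
We treat $W=(W^+,W^-)=(U,\bar U)$ as a pair of independent functions. Put $D=-\ii\partial_\theta$ and $\Sigma={\rm diag}(1,-1)$. Equation \eqref{NLS} becomes
\[
\cF(W):=\mu^{-1}(\omega\cdot D+\Sigma\Delta)W-\mathcal X(W)=0,\qquad
\mathcal X=(\partial_{W^-}H,-\partial_{W^+}H),
\]
where $H=(W^+W^-)^{q+1}/(q+1)+\mathtt k\e^{-2q-2}G(x,\e W^+,\e W^-)$. The corresponding action functional is invariant under translations of $\theta$. Hence, for every $W$,
\begin{equation}\label{ward}
\int\big(\cF(W)^+D_iW^--\cF(W)^-D_iW^+\big)\,d\theta\,dx=0,\qquad i=1,\dots,n.
\end{equation}

A \emph{site} is a pair $a=(k,\s)\in\Z^d\times\{\pm1\}$, and $-a=(-k,-\s)$. Distances between sites refer to $k$. A \emph{mode} $(\lambda,a)$, with \emph{label} $\lambda\in\frac12\Z^n$, is the function $e^{\ii(\lambda\cdot\theta+k\cdot x)}$ placed in the component $\s$. We use the $\ell^1$ norm for labels and the Euclidean norm on $\Z^d$. We have
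\[
\mu^{-1}(\omega\cdot D+\Sigma\Delta)=\varpi\cdot D-\mu^{-1}\cE,\qquad \cE(\lambda,a)=\s|k|^2-\jj^{(2)}\cdot\lambda .
\]

Let $\cC W=(\overline{W^-},\overline{W^+})$, and call $W$ \emph{real} if $\cC W=W$. An \emph{operator} is a matrix $X(\theta)$ indexed by sites. It is \emph{Hamiltonian} if $\Sigma X$ is self-adjoint and $\cC X\cC=-X$. It is \emph{symplectic} if it is invertible, $X^*\Sigma X=\Sigma$ and $\cC X\cC=X$. If $\ii X$ is Hamiltonian, then $e^X$ is symplectic. When $\xi$ is allowed to be complex, these three properties are required only for real $\xi$.

\subsection{Functional setting}\label{setting}
Put $\dd(k,k)=0$, and for $k\neq k^*$ define
\[
\dd(k,k^*)^{-1}=\min\big\{|v|+\min(|k\cdot v|,|k^*\cdot v|):\ v\in\Z^d,\ v\cdot(k-k^*)\ne0\big\}.
\]

\begin{lemma}\label{dist}
i) $\dd(k+h,k^*+h)\le(1+|h|)\dd(k,k^*)$.

ii) Let $k\ne k^*$, $r\ge1$ and $R:=\dd(k,k^*)^{-1}\ge5r^2$. Then $|k|,|k^*|\ge R-1$. For lattice vectors with $|v|,|v'|\le r$, the number $\s|k+v|^2-\s'|k+v'|^2$ either is unchanged when $k$ is replaced by $k^*$, or has modulus at least $R$ at both points.

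iii) Let $R_0\ge3$, $\mathtt a>1$ and $R_{j+1}=R_j^{\mathtt a}$. There are sets $Z_0,\dots,Z_d\subset\Z^d$, with $\#Z_j\le R_j^{2d(d+1)}$, such that every $k$ satisfies $\dd(k,k^*)\le R_j^{-\mathtt a}$ for some $j$ and some $k^*\in Z_j$.
\end{lemma}
\begin{proof}
i) Use $|v|+|k\cdot v|\le(1+|h|)(|v|+|(k+h)\cdot v|)$.

ii) A coordinate vector gives the first claim, which settles the case $\s\ne\s'$. If $\s=\s'$ and the number changes, then $|k\cdot(v-v')|\ge R-2r$, and the same holds for $k^*$. The modulus is then at least $2R-4r-r^2\ge R$.

iii) The spaces $Y_j(k)={\rm span}\{v\in\Z^d:|v|+|k\cdot v|\le R_j\}$ increase, so $Y_j(k)=Y_{j+1}(k)$ for some $j\le d$. Classify $k$ by this $j$, the space $Y_j(k)$, and the linear form $v\mapsto k\cdot v$ on it. For given $j$, a class is determined by $d(d+1)$ integers in $[-R_j,R_j]$. Let $Z_j$ contain one point of each class. If $k,k^*$ are in the same class and $v\cdot(k-k^*)\ne0$, then $v$ is not in $Y_{j+1}(k)=Y_{j+1}(k^*)$.
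\end{proof}

For $0<s,\rho\le1$ we use the algebra norm $\|W\|_s=\sum e^{s(|\lambda|+|k|)}|W_{\lambda,a}|$. For an operator $X$, let $X_{\ell,h}(k)$ be the $\ell$-th Fourier coefficient of its $2\times2$ entry from $k$ to $k+h$. We set
\[
|X|_{s,\rho}=\sum_{\ell,h}e^{s|\ell|+\rho|h|}\Big((1+|h|)\sup_ke^{s||k+h|-|k||}\|X_{\ell,h}(k)\|+{\rm Lip}_\dd X_{\ell,h}\Big).
\]
By Lemma \ref{dist} i) this is a Banach algebra norm, and $\|XW\|_s\le C|X|_{s,\rho}\|W\|_s$. Also for $\rho=0$, it controls $X(\theta)$ as an analytic family of bounded operators on $\ell^{a,p}$, $0\le a<s$. The operator of multiplication by $F$ has constant coefficients $F_{\ell,h}$, so
\begin{equation}\label{mult}
|F|_{s,\rho}\le C\rho^{-1}\|F\|_{s+2\rho}.
\end{equation}
The \emph{range} of $X$ is the supremum of the $|h|$ that occur. A function of $k$ is \emph{piecewise T\"oplitz} if it takes finitely many values and agrees at $k$ and $k^*$ whenever $\dd(k,k^*)$ is small enough. Such a function is Lipschitz for $\dd$.

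\section{Properties of the normal form}
The following statement is all that the iteration needs. It is proved in \S\S\ref{graph}--\ref{kernel}. Fix $s_0\le\frac16$ so that $G$ extends to $|{\rm Im}\,x|\le6s_0$, and put $W_*=(U_*,\bar U_*)$.

\begin{proposition}\label{NF}
Let $S$ be generic. Almost every point of $\R^n_+$ has a neighbourhood $\cO$, mapped diffeomorphically by $\varpi$ onto a closed cube, on which the following holds. All objects depend holomorphically on $\xi$ near $\cO$.

Each site $a=(k,\s)$ has an energy $E_a=-E_{-a}\in\frac12\Z$ and a type $\ty_a=\ty_{-a}\in\frac12\Z^n/\Z^n$. Both $E_a-\s|k|^2$ and $\ty_a$ are piecewise T\"oplitz. Call a vector \emph{compatible} if it contains only modes $(\ell,a)$ with $\ell\in\ty_a$. Call an operator compatible if its entry $(a,b)$ contains only harmonics $\ell\in\ty_a+\ty_b$.

\smallskip\noindent i) {\bf Reduction.} There are a real $2\pi$-periodic $W_0$, a symplectic $\Phi_0$ which maps the compatible vectors onto the $2\pi$-periodic ones, and compatible Hamiltonian operators $N_0,R_0$, such that
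\[
\Phi_0^{-1}\cF'(W_0)\Phi_0=\mu^{-1}(\omega\cdot D-E)-N_0-R_0 .
\]
The operator $N_0$ is independent of $\theta$, has finite range and commutes with $E$.

\smallskip\noindent ii) {\bf Smallness.} There is an operator $\Phi_*$ such that $N_0,\Phi_*^{\pm1}$ are independent of $\e$ and have finite norm, and
\[
\|W_0-W_*\|_{s_0}+\|\cF(W_0)\|_{s_0}+|R_0|_{s_0,s_0}+|\Phi_0-\Phi_*|_{s_0,s_0}\le C\e .
\]

\noindent iii) {\bf Non-degeneracy.} The sites $\pm(\jj_i,+)$ have $E=0$ and $\ty=0$. Their basis vectors $f_i^\pm$ satisfy $\Phi_*f_i^\pm=e^{\pm\ii\theta_i}f_i^\pm$. They carry a diagonal block
$\left(\begin{smallmatrix}\mathsf H&\mathsf H\\-\mathsf H&-\mathsf H\end{smallmatrix}\right)$
of $N_0$, with $\mathsf H$ invertible. On the remaining sites with $E=0$ and $\ty=0$, the operator $N_0$ is invertible.

\smallskip\noindent iv) {\bf Melnikov conditions.} The eigenvalues of $N_0$ form a finite list of analytic functions. If $\vartheta,\vartheta'$ occur on sites of types $\ty,\ty'$ and $0\ne\ell\in\ty+\ty'$, then $\varpi\cdot\ell-\vartheta+\vartheta'\not\equiv0$.
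\end{proposition}

A \emph{shell} is the finite set of all sites with given $(E,\ty)$. On a shell $|k|^2$ varies by $O(1)$. All but finitely many shells are \emph{definite}, meaning that $\s$ is constant on them. Let $n_f$ be the largest size of an indefinite shell. On a definite shell, a Hamiltonian operator is Hermitian.

\section{A KAM theorem}
We fix $\cO$ and use $\varpi$ as coordinates on it. Constants $C$ do not depend on $\e$ or on the step. Put
\[
\tau_0=(d+3)^{d+1},\quad\chi=\tau_0+2,\quad\mathtt a=2d(d+1)+n+2d+2,
\]
\[
\tau=\chi\mathtt a^{d+1},\qquad\tau_1=n_f^2\tau+1 .
\]
Lemma \ref{inv} will give an exponent $\tau_2\ge\tau_1$ which depends only on these numbers. With $\mathtt b=100n_f\chi\tau_2$ we set
\[
K_0^{-\mathtt b}=\e^{3/4},\quad K_{\nu+1}=K_\nu^\chi,\quad\delta_\nu=K_\nu^{-\mathtt b},\quad\rho_\nu=K_\nu^{-\tau_0},\quad s_{\nu+1}=s_\nu-3\rho_\nu .
\]
We always assume that $\e$ is small. Then $K_0$ is large and $s_\nu>s_0/2$.

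\begin{proposition}\label{KAM}
There are compact sets $\cO=\cO_0\supset\cO_1\supset\cdots$, defined by \eqref{mel} below, and $W_\nu,\Phi_\nu,N_\nu,R_\nu$, holomorphic on the complex $K_\nu^{-\tau_1}$-neighbourhood $\mathcal U_\nu$ of $\cO_\nu$, which satisfy Proposition \ref{NF} i). The range of $N_\nu$ is at most $K_\nu$, and
\[
\|\cF(W_\nu)\|_{s_\nu}\le\delta_\nu,\qquad|R_\nu|_{s_\nu,\rho_\nu}\le\delta_\nu .
\]
In the norms of step $\nu+1$, the increments of $W,\Phi^{\pm1},N$ from step $\nu$ to step $\nu+1$ are at most $\delta_\nu^{3/4}$.
\end{proposition}

The proof takes the next two subsections. We assume that step $\nu$ has been reached, omit the index $\nu$, and write $+$ for $\nu+1$. The norms of $\Phi^{\pm1}$ and $N$ are bounded by $C$, and $\rho K_+=K^2$. Put $\cD=\mu^{-1}(\omega\cdot D-E)-N$.

\subsection{The small divisors}
Join two sites of the same shell when their distance is at most $K$. The connected components are the \emph{clusters}. They are preserved by $N$, and each indefinite shell is a single cluster.

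\begin{lemma}\label{clu}
i) Every cluster has diameter at most $K^{\tau_0}=\rho^{-1}$.

ii) Let $0<\dd:=\dd(k,k^*)\le K_+^{-3}$. Let $\fa,\fb$ be clusters within distance $K_+$ of $k$, and let $\fa^*,\fb^*$ be their translates by $k^*-k$. Then $\fa$ and $\fa^*$ are definite clusters of the same type, and $\|N_\fa-N_{\fa^*}\|\le CK_+\dd$. The numbers $E_\fa-E_\fb$ and $E_{\fa^*}-E_{\fb^*}$ are equal, or both have modulus at least $1/(2\dd)$.
\end{lemma}
\begin{proof}
i) Fix $k$ in the cluster. Let $Y_R$ be the span of the vectors $v=k'-k$ with $k'$ in the cluster and $|v|\le R$. For some $R=K^{(d+3)^j}$, $0\le j\le d$, we have $Y_R=Y_{R^{d+3}}$. The generators satisfy $|k\cdot v|\le R^2$, because $|k'|^2-|k|^2=O(1)$. By Cramer's rule the projection of $k$ on $Y_R$ has norm at most $R^{d+2}$.

If $k'$ is in the cluster and $|k'-k|\le R^{d+3}$, then $k'-k\in Y_R$. The squared norms of the two projections then differ by $O(1)$, so $|k'-k|\le3R^{d+2}$. Steps of length $K$ cannot cross the gap between these two radii.

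ii) Apply Lemma \ref{dist} i) and ii), with $r=2K_+$. In the ball of this radius the translation preserves $\ty_a$ and $E_a-\s|k|^2$. This gives the alternative for the energies, so the translation also preserves the relation defining the clusters. The bound on $N$ follows from the Lipschitz part of its norm.
\end{proof}

We define $\cO_+$ as the set of points of $\cO_\nu$ where
\begin{equation}\label{mel}
|\mu^{-1}(\omega\cdot\ell-E_\fa+E_\fb)-\zeta+\zeta'|\ge K^{-\tau},\qquad 0<|\ell|\le K_+,\quad\ell\in\ty_\fa+\ty_\fb .
\end{equation}
Here $\fa,\fb$ are any clusters at distance at most $K_+/2$, and $\zeta,\zeta'$ are any eigenvalues of $N_\fa,N_\fb$. These are the second Melnikov conditions. We also impose the first ones, which are \eqref{mel} with $\fa$ arbitrary and with $E_\fb,\ty_\fb,\zeta'$ replaced by $0$.

Let $\Gamma$ truncate compatible vectors to $|\ell|\le K_+$. We define two projections on compatible operators. The first, $\Pi_0$, keeps the entries with $\ell=0$, $E_a=E_b$ and $|h|\le K_+$. The second, $\Pi$, keeps the blocks $(\ell,\fa,\fb)$ with $|\ell|\le K_+$, ${\rm dist}(\fa,\fb)\le K_+/2$ and $(\ell,E_\fa-E_\fb)\ne(0,0)$. Finally, let $\cJ$ be the rank $n$ map
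\[
f_i^+-f_i^-\mapsto f_i^++f_i^-\mapsto0
\]
on the tangential modes with $\ell=0$, extended by zero to all other modes.

\begin{lemma}\label{inv}
On $\mathcal U_+$, the map $\cD-\cJ$ is invertible on the image of $\Gamma$, and $[\cD,\cdot\,]$ has an inverse $\mathcal G$ on the image of $\Pi$. For $s\le1$, these inverses and the projections $\Pi,\Pi_0$ have norm at most $K^{\tau_2}$ with respect to $\|\cdot\|_s$ and $|\cdot|_{s,\rho}$.
\end{lemma}
\begin{proof}
Both maps split into blocks, indexed by $(\ell,\fa)$ and by $(\ell,\fa,\fb)$. We claim that on $\cO_+$ each block has an inverse of Euclidean norm at most $K^{\tau_1}$.

If $\ell=0$ and the energy, or the energy difference, is not zero, this follows from $|\mu|\ll1$. On the shell $(0,0)$, the matrix $N+\cJ$ is close to $N_0+\cJ$, which is invertible by Proposition \ref{NF} iii). If $\ell\ne0$, diagonalize $N$ unitarily on the definite clusters. The block splits into matrices of size at most $n_f^2$, each a scalar plus a bounded matrix. The claim then follows from \eqref{mel} and Cramer's rule.

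Within distance $K_+^{-\tau_1}$ of a point of $\cO_+$, Cauchy's estimate shows that a block varies by at most $C(K_++K^{\tau_1})K_+^{-\tau_1}\ll K^{-\tau_1}$. So the bound holds on $\mathcal U_+$, up to a factor $2$.

By Lemma \ref{clu} i), the exponential weights in our norms vary by a bounded factor on each block. The sizes of the blocks and the number of pairs $(\ell,h)$ involved are polynomial in $K$. This gives all the bounds, except for the Lipschitz quotients at pairs with $\dd=\dd(k,k^*)\le K_+^{-3}$. For these we use Lemma \ref{clu} ii). The projections treat a block and its translate in the same way. If the two energy differences are equal, the two inverses differ by at most $CK^{2\tau_1}K_+\dd$, by the resolvent identity. Otherwise both inverses are $O(\dd)$. By Lemma \ref{dist} i), the two blocks of the argument $Y$ differ, in each weighted entry, by at most $CK_+\dd|Y|_{s,\rho}$. The remaining bounds follow.
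\end{proof}

\subsection{The algorithm}
\emph{Correction of the torus.} Put
\[
\mathcal Y(z)=\Phi^{-1}\cF(W+\Phi z)-\cD z=\Phi^{-1}\cF(W)-Rz+O(\|z\|_s^2).
\]
The last term is analytic in $z$, with uniform bounds. So $z\mapsto-(\cD-\cJ)^{-1}\Gamma\mathcal Y(z)$ is a contraction on a ball of radius $CK^{\tau_2}\delta$. Its fixed point is real, by uniqueness, and satisfies
\begin{equation}\label{zb}
\|z\|_s\le CK^{\tau_2}\|\cF(W)\|_s .
\end{equation}
For $W_+=W+\Phi z$ we obtain
\[
\Phi^{-1}\cF(W_+)=\cJ z+(1-\Gamma)\mathcal Y(z),\qquad\|(1-\Gamma)\mathcal Y(z)\|_{s-\rho}\le e^{-K^2}.
\]
Write $\cJ z=\sum y_i(f_i^++f_i^-)$ and insert this formula in \eqref{ward}. We get a linear system for $y$ with right hand side $O(e^{-K^2})$. Since $\Phi$ and $W_+$ are close to $\Phi_*$ and $W_*$, its matrix is close to a nonzero multiple of ${\rm diag}(\sqrt{\xi_i})$. Hence $\|\cF(W_+)\|_{s-\rho}\le Ce^{-K^2}\le\delta_+$.

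The difference $\cF'(W_+)-\cF'(W)$ is a multiplication operator. By \eqref{mult},
\[
\Phi^{-1}\cF'(W_+)\Phi=\cD-R',\qquad|R'|_{s-2\rho,\rho}\le K^{2\tau_2}\delta .
\]

\emph{Correction of the normal form.} For $Y$ in the image of $\Pi$ put $X=\mathcal GY$. Then $e^{-X}(\cD-R')e^X=\cD+Y-R'-\mathcal Q(Y)$, where
\[
\mathcal Q(Y)=e^{-X}R'e^X-R'-\int_0^1(e^{-tX}Ye^{tX}-Y)\,dt .
\]
In the norm $|\cdot|_{s-2\rho,\rho}$ we have $|\mathcal Q|\le C|X|(|R'|+|Y|)$. So $Y\mapsto\Pi(R'+\mathcal Q(Y))$ is a contraction on the ball of radius $2K^{\tau_2}|R'|$. At its fixed point we set
\[
\Phi_+=\Phi e^X,\quad N_+=N+\Pi_0(R'+\mathcal Q),\quad R_+=(1-\Pi-\Pi_0)(R'+\mathcal Q).
\]
The projections preserve Hamiltonian operators, and $\ii X$ is Hamiltonian when $Y$ is. Hence all the algebraic properties persist. The increments are $O(K^{4\tau_2}\delta)$, which is less than $\delta^{3/4}$. Every entry of $R_+$ has $|\ell|>K_+$ or $|h|>K_+/2$, so $|R_+|_{s-3\rho,\rho/2}\le e^{-K^2/4}\le\delta_+$. The fixed points depend holomorphically on the parameters. This proves Proposition \ref{KAM}.\qed

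\subsection{Measure estimates}
We use the following case of \cite[Theorem 1]{PR}. \emph{Let a monic polynomial of degree $m$ have complex coefficients of class $C^{m-1,1}$ on a compact interval. Then every continuous root $\zeta$ is absolutely continuous, and $\|\zeta'\|_{L^1}$ is bounded in terms of $m$, an upper bound for the length of the interval, and the $C^{m-1,1}$ norms of the coefficients.} Recall that on an interval all the roots can be chosen continuous.

\begin{proposition}\label{meas}
The measure of $\cO\setminus\bigcap_\nu\cO_\nu$ tends to $0$ as $\e\to0$.
\end{proposition}
\begin{proof}
Fix a large $L$, independent of $\e$.

\emph{Small $\ell$.} Let $|\ell|_\infty<3L$. Then \eqref{mel} can fail only if $\jj^{(2)}\cdot\ell=E_\fa-E_\fb$. On every cluster, the eigenvalues of $N_\nu$ are within $o(1)$ of those of $N_0$, uniformly in $\nu$. So at a point of failure one of finitely many functions $\varpi\cdot\ell-\vartheta+\vartheta'$ is $o(1)$. For the first conditions, $\vartheta'=0$ is the tangential eigenvalue. By Proposition \ref{NF} iv), these points have measure $o(1)$.

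\emph{Extension of the eigenvalues.} Multiply each $N_{\nu+1}-N_\nu$ by a real cutoff function at scale $K_{\nu+1}^{-\tau_1}$, equal to $1$ on $\cO_{\nu+1}$ and supported within distance $\frac12K_{\nu+1}^{-\tau_1}$ of it. Summing, we get operators $\tilde N_\nu$ on $\cO$, for $\nu\le\infty$, with $\tilde N_\nu=N_\nu$ on $\cO_\nu$. By Cauchy's estimates and the choice of $\mathtt b$, they are uniformly bounded in $C^{n_f}$. The ordered eigenvalues of $\tilde N_\nu$ on a definite cluster are therefore $L$-Lipschitz. On an indefinite shell, and at points of $\cO_\nu$, each eigenvalue of $N_\nu$ is within $C\delta_\nu^{3/(4n_f)}\le K_\nu^{-\tau}$ of an eigenvalue of $\tilde N_\infty$. We replace it by the latter.

Let $I$ be the intersection of $\cO$ with a line parallel to the $i$-th axis. By the quoted theorem, the eigenvalues of $\tilde N_\infty$ on the indefinite shells have derivatives bounded in $L^1(I)$. By the Hardy--Littlewood maximal inequality, they are $L$-Lipschitz outside a set $I_L\subset I$ of measure at most $C/L$. This set does not depend on $\nu$. If $|\ell_i|\ge3L$, then for any $\varsigma>0$
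\begin{equation}\label{line}
\text{a given divisor has modulus $\le\varsigma$ on a subset of $I\setminus I_L$ of measure $\le2\varsigma$.}
\end{equation}

\emph{Counting.} Fix the step, and consider the conditions with $|\ell_i|\ge3L$. A first condition can fail only if $|E_\fa|\le CK_+$. By \eqref{line}, these conditions remove measure at most $CK_+^{n+d}K^{-\tau}$ from $I\setminus I_L$.

Suppose that a second condition fails for $(\ell,\fa,\fb)$, so that $|E_\fa-E_\fb|\le CK_+$. Take $k$ in $\fa$ and apply Lemma \ref{dist} iii) with $R_0=K_+$. We get $k^*\in Z_j$. Note that $K^{-\tau}=R_d^{-\mathtt a}$. By Lemma \ref{clu} ii) and Weyl's inequality, or trivially if $k=k^*$, some divisor of $(\ell,\fa^*,\fb^*)$ has modulus at most $CK_+R_j^{-\mathtt a}$. For each $k^*$ there are at most $CK_+^{n+2d}$ such divisors. So these conditions remove measure at most
\[
C\sum_{j=0}^dK_+^{n+2d+1}R_j^{2d(d+1)-\mathtt a}\le CK_+^{-1}.
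\]

We sum over $\nu$, apply Fubini's theorem, and sum over $i$. The excluded set has measure at most $C/L+o(1)$, and $L$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
On $\bigcap\cO_\nu$ the sequences of Proposition \ref{KAM} converge in $\|\cdot\|_{s_0/2}$ and $|\cdot|_{s_0/2,0}$. The limits satisfy $\cF(W_\infty)=0$ and $\|W_\infty-W_*\|_{s_0/2}\le C\e^{9/16}$. The map $\Phi_\infty$ turns the linearized equation into $\dot z=\ii(E+\mu N_\infty)z$.

On each definite shell with $\s=+$ we diagonalize $N_\infty$ by a unitary matrix, and on the opposite shell we use its conjugate. This change is symplectic. It is bounded on $\ell^{a,p}$, because the weights are comparable on a shell. So the torus is reducible.

Finitely many sets $\cO$ cover $[\frac12,\frac32]^n$ up to arbitrarily small measure. We let their number grow slowly as $\e\to0$ and use Proposition \ref{meas}. Finally we remove the null set where $\omega$ is resonant and pass to a compact subset. The assertion on $G(|u|^2)$ is proved in \S\ref{doubling}.
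\end{proof}

\section{The normal form}\label{graph}
Put $\eta(\lambda)=\sum\lambda_i$ and $\pi(\lambda)=\sum\lambda_i\jj_i$. We shall use the identity
\begin{equation}\label{Q}
Q(\lambda):=\sum_{i<l}\lambda_i\lambda_l|\jj_i-\jj_l|^2=\eta(\lambda)\,\jj^{(2)}\cdot\lambda-|\pi(\lambda)|^2 .
\end{equation}
By genericity, an integer vector with $|\lambda|_\infty\le8nq$ and $Q(\lambda)=0$ lies on a coordinate axis.

Let $c_q(\ell)$ be the Fourier coefficients of $(q+1)|P|^{2q}+q|P|^{2q-2}(P^2+\bar P^2)$. Each is a polynomial in $\sqrt\xi$, divisible by $\prod\xi_i^{|\ell_i|/2}$, and $c_q(-\ell)=c_q(\ell)$. For $\eta(\ell)\in\{0,\pm2\}$ it is nonzero exactly when $|\ell|\le2q$.

To a mode we attach $c=\eta(\lambda)-\s$ and $h=k-\pi(\lambda)$. Let $\mathcal X_0$ denote $\mathcal X$ for $G=0$. The operator $\mathcal X_0'(W_*)$ couples only modes with the same $c$, the same $h$ and $\lambda-\lambda'\in\Z^n$. The corresponding entry is $\s c_q(\lambda-\lambda')$.

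\subsection{The graph and its blocks}
Join two such modes by an edge if $0<|\lambda-\lambda'|\le2q$ and they have the same $\cE$. In a connected component the label determines the mode. Translations of the label by $\frac12\Z^n$ permute the components.

\begin{definition}\label{adm}
A finite set $V\subset\Z^n$, with signs $\s:V\to\{\pm1\}$, is \emph{admissible} if:
\begin{itemize}
\item[(a)] $c=\eta(\lambda)-\s(\lambda)$ is constant on $V$;
\item[(b)] each product $\lambda_i\lambda_l$, $i\ne l$, agrees on $V$ with an affine function;
\item[(c)] no two points of $V$ differ by a vector $2e_i$.
\end{itemize}
\end{definition}
Subsets and translates of admissible sets are admissible. So are the \emph{slices} $V\cap\{\lambda_i={\rm const}\}$, viewed in $\Z^{n-1}$.

\begin{lemma}\label{comp}
Every component has at most $2n$ vertices, and they lie over distinct sites. The modes $\pm(e_i,(\jj_i,+))$ form a component $C_*$. If a component is not a translate of $C_*$, then its labels form an admissible set up to translation, and it does not lie over two opposite sites. Only finitely many sites lie under components containing both signs.
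\end{lemma}
\begin{proof}
Let $V$ be the set of labels of a connected subgraph with at most $2n+1$ vertices. Translate it so that $V\subset\Z^n$ and $c=0$. By \eqref{Q},
\[
Q(\lambda)=|h|^2+2h\cdot\pi(\lambda)-\cE\eta(\lambda)\quad\text{on }V,
\]
so $Q$ is affine on $V$. This property is invariant under translations, so we may now assume $0\in V$. Then $|\lambda|\le4nq$ on $V$.

The linear relations among the vectors $(1,\lambda)$, $\lambda\in V$, are spanned by relations with at most $n+2$ integer coefficients $m_\lambda$, with $|m_\lambda|\le(5nq)^{n+1}$ by Cramer's rule. For each of them $\sum m_\lambda Q(\lambda)=0$. Genericity gives $\sum m_\lambda\lambda_i\lambda_l=0$ for $i\neq l$, which is (b).

On the points of one sign $\eta$ is constant, so each $\lambda_i^2$ is also affine there. The affine functions on these points thus form an algebra which separates points, and hence contains all functions. So the points of one sign are affinely independent in a hyperplane, and there are at most $n$ of them. This proves the bound $2n$. The $2n$ modes of $C_*$ are mutually adjacent, so they form a component.

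For two vertices of a component, \eqref{Q} gives $Q(\lambda-\lambda')=-|k-k'|^2$ if the signs agree, and $Q(\lambda-\lambda')=|k+k'|^2$ otherwise. Hence the two sites are equal or opposite exactly when $\lambda-\lambda'$ is $0$ or $\pm2e_i$, respectively. In the second case the sites are $\pm(\jj_i,+)$, and the component is a translate of $C_*$. Finally, an edge between opposite signs forces $|k|^2+|k'|^2\le2q\max|\jj_i|^2$.
\end{proof}

Write $P=\sum z_i$. Averaging the identity $\partial_{z_i}\partial_{\bar z_i}|P|^{2q+2}=(q+1)^2|P|^{2q}$ gives
\[
\kappa_i:=(q+1)A_q-\varpi_i=\xi_i\,\partial_{\xi_i}^2A_{q+1}/(q+1).
\]
For a set $V$ of labels with signs, define the real symmetric matrix
\[
(M_V)_{\lambda\lambda}=\s(\lambda)\,\kappa\cdot\lambda,\qquad(M_V)_{\lambda\lambda'}=c_q(\lambda-\lambda')\quad(\lambda\ne\lambda').
\]
Let $\mathcal V$ be the part of $\mathcal X_0'(W_*)$ which changes $\cE$. For $G=0$ we have $\cF'(W_*)=\mathcal L-\mathcal V$, where
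\begin{equation}\label{TC}
\mathcal L=-\mu^{-1}\cE-\bigoplus_CT_C,\qquad T_C=\Sigma M_V-c\,(q+1)A_q .
\end{equation}
Here $C$ runs over the components, and $V$ is the set of labels of $C$. We have $T_{C+\ell}=T_C-\varpi\cdot\ell$ and $T_{-C}=-T_C$.

\subsection{The tangential block}
For complex amplitudes $z_i$, the coefficient of $e^{\ii\phi_i}$ in $|P|^{2q}P$ is $\varpi_i(|z_1|^2,\dots,|z_n|^2)z_i$. Differentiating, we see that $T_{C_*}$ has the form stated in Proposition \ref{NF} iii), with $\mathsf H_{il}=\sqrt{\xi_i\xi_l}\,\partial_l\varpi_i$. In particular it is nilpotent.

Put $\kappa_*=q^2(q+1)/2$. At $\xi=e_1$, for $i,l\ge2$,
\[
\partial_1\varpi_1=q,\qquad\partial_1\varpi_i=q(q+1),\qquad\partial_l\varpi_i=\kappa_*(2-\delta_{il}).
\]
Eliminating the first entry leaves the matrix $-\kappa_*(\delta_{il}+2/q)$, which is negative definite. So almost everywhere $\varpi$ is a local diffeomorphism and $\mathsf H$ is invertible.

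\section{Normal form reduction}
\subsection{The phase shift}
Up to scalar summands there are finitely many matrices $T_C$. Near almost every $\xi$, their eigenvalues and spectral projections are therefore analytic. Consider the pairs $(\vartheta,\ty)$, where $\vartheta$ is an eigenvalue function of some $T_C$ and $\ty$ is the class modulo $\Z^n$ of the labels of $C$. The group $\frac12\Z^n$ acts freely on them by
$(\vartheta,\ty)\mapsto(\vartheta-\varpi\cdot\ell,\ty+\ell)$, with finitely many orbits.

We choose a set $\Upsilon$ of representatives which is invariant under $\vartheta\mapsto\bar\vartheta$ and $\vartheta\mapsto-\vartheta$. It suffices to find in each orbit a point fixed by all the symmetries which preserve that orbit. An orbit preserved by conjugation consists of real functions. If an orbit is preserved by $\iota\vartheta=-\vartheta$ or by $\iota\vartheta=-\bar\vartheta$, then $\iota\vartheta=\vartheta-\varpi\cdot\ell$ with $\ell\in\Z^n$. The translate by $\ell/2$ is then the unique point fixed by $\iota$, and we choose it. In particular $(0,0)\in\Upsilon$. In all other orbits we choose a representative with $\ty=0$.

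Take one component $C$ from each translation class. Let $Y_\ell\subset\mathbb C^C$ be the sum of the generalized eigenspaces whose pairs are moved into $\Upsilon$ by $\ell$. Conjugate eigenvalues have the same $\ell$, and $\Sigma T_C$ is real symmetric. So $\mathbb C^C=\bigoplus Y_\ell$ is a $\Sigma$-orthogonal decomposition.

Choose an adapted $\Sigma$-orthonormal basis, locally analytic in $\xi$. By Sylvester's law we can index it by the sites $a$ under $C$, so that $y_a\in Y_{\ell_a}$ has the sign of $a$. Let $\Phi_*$ send the basis vector of $a$ to $e^{\ii\ell_a\cdot\theta}y_a$. Let $E_a$ and $\ty_a$ be the value of $\cE$ and the class of the labels on $C+\ell_a$. On the sites under $C$, the map $\Phi_*$ is a constant $\Sigma$-unitary matrix multiplied on both sides by diagonal phases. By \eqref{TC},
\[
\Phi_*^{-1}\mathcal L\Phi_*=\mu^{-1}(\omega\cdot D-E)-N_0 ,
\]
where $N_0$ is constant and preserves the shells. Its eigenvalues, paired with their types, belong to $\Upsilon$.

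We make the choices as follows. For $C_*$ the basis consists of the modes. By Lemma \ref{comp}, the other classes come in distinct pairs $C,-C$, and we take bases exchanged by $\cC$. Thus $\Phi_*$ is symplectic. If $C$ has only positive signs, we let all choices depend only on its set of labels up to translation. By Lemma \ref{dist} ii), if $\dd(k,k^*)$ is small, the components through $(\lambda,(k,\s))$ and $(\lambda,(k^*,\s))$ have the same labels. Hence $\ty_a$, $E_a-\s|k|^2$ and the finitely many coefficients of $\Phi_*^{\pm1}$ and $N_0$ are piecewise T\"oplitz.

\begin{proof}[Proof of Proposition \ref{NF}]
Item iv) holds because $\Upsilon$ meets each orbit once. By Proposition \ref{first} below, the pair $(0,0)$ occurs only on $C_*$. This gives iii) outside a null set.

For $G=0$, the function $\cF(W_*)$ contains only modes with $c=h=0$ and $|\lambda|\le2q+1$. The labels $\pm e_i$ are absent by \eqref{freq}. On the other modes $\cE=-\s Q(\lambda)\ne0$. For general $G$, let $F$ be the part of $\cF(W_*)$ on which $\cE\ne0$, and put $W_0=W_*+\mu\cE^{-1}F$. Since $\mathcal X-\mathcal X_0=O(\e)$, we get in $\|\cdot\|_{3s_0}$
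\begin{equation}\label{init}
\cF(W_0)=\cF(W_*)-F+O(\mu)=O(\e).
\end{equation}

Solve $[-\mu^{-1}\cE,X]=\mathcal V$ by dividing the entries of $\mathcal V$ by nonzero integers. By Lemma \ref{dist} ii) their reciprocals are Lipschitz for $\dd$, so $|X|_{s_0,s_0}=O(\mu)$. Moreover $\ii X$ is Hamiltonian and is a $2\pi$-periodic trigonometric polynomial in $\theta$. Therefore
\begin{equation}\label{R0}
e^{-X}\cF'(W_0)e^X=\mathcal L-(\mathcal X-\mathcal X_0)'(W_*)+O(\mu).
\end{equation}
With $\Phi_0=e^X\Phi_*$ we obtain i) and ii).
\end{proof}

\subsection{The doubling of the periods}\label{doubling}
\begin{proof}[End of the proof of Theorem \ref{main}]
Let $G=G(|u|^2)$. Then $\cF$ preserves the functions supported on $c=h=0$, and at such a function $\cF'$ preserves $c$ and $h$. Let $c_a,h_a$ be the values on $C+\ell_a$. Every operation of the algorithm respects this grading, so $N_\infty$ couples only sites with the same $(\ty_a,E_a,c_a,h_a)$.

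We claim that $\ty_a\ne0$ implies $(E_a,c_a,h_a)\ne0$. Suppose not, and let $T$ be the matrix of $C+\ell_a$. By the choice of $\Upsilon$, the matrices $T$ and $-T$ have a common eigenvalue on an open set, hence for all $\xi$. At $\xi=e_i$ we have $T={\rm diag}(q\lambda_i)$, so $\lambda_i+\lambda_i'=0$ for two labels, possibly equal. Thus all labels satisfy $|2\lambda|_\infty\le8nq$. They also satisfy $Q(2\lambda)=0$ and $\eta(\lambda)=\pm1$. So $\lambda=\pm e_i$ and $\ty_a=0$, a contradiction.

We can therefore choose bounded vectors $\ell'_a\in\ty_a$, depending only on $(\ty_a,E_a,c_a,h_a)$, with $\ell'_{-a}=-\ell'_a$. The operator ${\rm diag}(e^{\ii\ell_a'\cdot\theta})$ is symplectic and commutes with $N_\infty$. Composing $\Phi_\infty$ with it gives a $2\pi$-periodic reduction, which we diagonalize as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Any two distinct sites form a generic set. Here an edge between opposite signs requires $|k|^2+|k'|^2=2$ and $k_2=k_2'$. So the components with both signs, apart from the translates of $C_*$, are single edges over $k=(0,1)$ or over $k=(0,-1)$. With the labels $\pm(\frac12,\frac12)$ they have $\cE=0$, and at $\xi=(1,1)$ their matrix is
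$\left(\begin{smallmatrix}8&12\\-12&-8\end{smallmatrix}\right)$.
For nearby $\xi$ its eigenvalues remain purely imaginary. Hence these four sites have $E=0$ and $\ty=(\frac12,\frac12)$. All other eigenvalues of $N_0$ are real.

The term $\e^2\cos(2x_2)|U_*|^6U_*$ has $\cE=|k|^2-1\ne0$ on all its modes. So $\cF(W_0)=O(\e^4)$ by \eqref{init}, while $R_0=O(\e^2)$ by \eqref{R0}. Using \eqref{zb} at the first step, and $\delta_1^{3/4}=o(\e^2)$ for the others, we find $N_\infty=N_0+\Pi_0R_0+o(\e^2)$.

We compute its compression to the four sites from \eqref{R0}, at $\xi=(1,1)$. The mean of $4|P|^6$ is $80$, and the $(1,1)$ coefficient of $3|P|^4P^2$ is $60$. On the functions that are even, respectively odd, in $x_2$ we get, up to $o(\e^2)$,
\[
\begin{pmatrix}8\pm40\e^2&12\pm30\e^2\\-12\mp30\e^2&-8\mp40\e^2\end{pmatrix}.
\]
The squares of the eigenvalues are $-80\mp80\e^2+o(\e^2)$. By first order perturbation theory and continuity in $\xi$, the two positive Lyapunov exponents are distinct for $\xi$ near $(1,1)$.

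So the real solutions of the linearized equation with the fastest decay as $t\to-\infty$ form a line over each $\theta$. This line is spanned by $\Phi_\infty(\theta)z$, with $z$ real and supported on sites of type $(\frac12,\frac12)$. That vector changes sign when $\theta_1$ increases by $2\pi$, so the line bundle over $\T^2$ is not trivial. A reduction without doubling would trivialize it.
\end{proof}

\section{The kernel of the normal form}\label{kernel}
\begin{proposition}\label{first}
If a component $C$ has integer labels and is not a translate of $C_*$, then $\det T_C\not\equiv0$.
\end{proposition}

Put $B=(q+1)(\sum_i\kappa_i-qA_q)$. The proposition follows from two lemmas.

\begin{lemma}\label{L1}
If $n\ge1$, $V$ is admissible and $0\notin V$, then $\det M_V\not\equiv0$.
\end{lemma}
\begin{lemma}\label{L2}
If $n=2$, $q\ge2$, $m\in\Z\setminus\{0\}$ and $V$ is admissible, then $\det(M_V+mB\Sigma)\not\equiv0$.
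\end{lemma}

Note that at $\xi_i=0$ these matrices split into the corresponding matrices of the slices $\lambda_i={\rm const}$.

\begin{proof}[Proof of Proposition \ref{first}]
Suppose $\det T_C\equiv0$. At $\xi=e_1$ the matrix $T_C$ is diagonal, with entries $q\lambda_1-c(q+1)$. So $c=mq$ with $m\in\Z$. For $V'=V-m(q+1)(1,\dots,1)$ we have $\Sigma T_C=M_{V'}+mB\Sigma$. The constant of $V'$ is $m(q-n(q+1))$, which differs from $\pm1$ because $n\ge2$. Hence $0\notin V'$. If $m=0$ or $q=1$, then $mB=0$ and we contradict Lemma \ref{L1}. Otherwise we set $\xi_3=\dots=\xi_n=0$ and contradict Lemma \ref{L2}.
\end{proof}

\subsection{One dominant amplitude}
Let $M=M_V+mB\Sigma$, where $m=0$ unless $n=2$. Define
\[
\alpha=2+\frac2q\in(2,4],\qquad\beta=\frac{2(q-1)^2}{3q(q+1)}\in\Big[0,\frac23\Big),\qquad\gamma=q+1-\frac2q .
\]
Take $\xi=(1,t^2,\dots,t^2)$ with $t\to0$. For distinct $i,l\ge2$ the leading terms are
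\[
\kappa_1\sim q,\qquad\kappa_i\sim\kappa_*t^2,\qquad B\sim\gamma\kappa_*t^2\quad(n=2),
\]
\[
c_q(e_1\pm e_i)\sim q(q+1)t,\quad c_q(3e_1-e_i)\sim q(q-1)t,\quad c_q(e_i\pm e_l)\sim2\kappa_*t^2 .
\]
Let $V^0=V\cap\{\lambda_1=0\}$. At $t=0$ the matrix $M$ is diagonal, and it is invertible on $V\setminus V^0$.

For $w\in V\setminus V^0$ and $v\in V^0$, write $w\to v$ if $w-v\in\Z e_1\pm e_i$ for some $i\ge2$. In that case $\s(w)w_1$ equals $1$, $-1$ or $3$, and we give $w$ the weight $g(w)=\alpha$, $-\alpha$ or $\beta$, respectively. The Schur complement of $M$ on $V^0$ is $\kappa_*t^2(\mathsf S+O(t))$, where
\begin{equation}\label{schur}
\mathsf S_{vv'}=\s(v)(\eta(v)+m\gamma)\delta_{vv'}+2\cdot\mathbf 1_{|v-v'|=2}-\sum_{w\to v,\ w\to v'}g(w).
\end{equation}
So $\det M\equiv0$ implies $V^0\ne\emptyset$ and $\det\mathsf S=0$. Any index can play the role of $1$.

Both proofs lead to the following situation in the plane $\Z e_1+\Z e_2$. By (b), this plane contains at most two points of $V$ of each sign, since $\lambda_1\lambda_2$ is strictly concave on the lines $\eta={\rm const}$. Suppose that $v^1\in\Z e_1$ and $v^2\in\Z e_2$ belong to $V$. A point $w\to v^2$ in the plane has $\s(v^2)(w-v^2)$ equal to
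\begin{equation}\label{list}
(1,-1),\ (-1,1),\ (-1,-1)\ \text{ or }\ (-3,1),\qquad\text{with weight }\ \alpha,\ -\alpha,\ \alpha,\ \beta .
\end{equation}
By (c), the first and the third cannot both occur. So the sum of these weights is $g_2=j\alpha+j'\beta$, with $j\in\{0,\pm1\}$ and $j'\in\{0,1\}$. Define $g_1$ by exchanging the two indices, and suppose that
\begin{equation}\label{two}
1+\s(v^i)(c+m\gamma)=g_i,\qquad i=1,2 .
\end{equation}
The sum $g_1+g_2$ is either larger than $2$ or smaller than $\frac43$. Hence $\s(v^1)=\s(v^2)$ and $g_1=g_2$. Changing the signs of $V,\s,m$ leaves $M$ unchanged, so we may assume that both signs are positive. Then
\begin{equation}\label{r}
v^1=re_1,\qquad v^2=re_2,\qquad r+m\gamma=j\alpha+j'\beta .
\end{equation}
The number $j$ is the same for $g_1$ and $g_2$, and so is $j'$ when $q\ge2$. If $r\ne0$, the plane has no other positive point. From \eqref{list} we conclude:

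\smallskip\noindent(P)\quad If $|r|=1$, then $j\ne-r$. If $|r|\ge2$ and $j\ne0$, then $j=1$, and the points of $V$ in the plane are the two pairs $\{v^i,v^i-(1,1)\}$. These pairs are at distance $2|r|$.

\subsection{Proof of Lemma \ref{L1}}
We use induction on $n$. For $n=1$ the set $V$ is a single nonzero point, and the claim is clear. Let $n\ge2$ and suppose $\det M_V\equiv0$. We may assume that $V$ is connected by edges of length at most $2q$.

Setting $\xi_i=0$, we see that some slice contains its origin. So $V$ contains a point $v^i=r_ie_i$, with $r_i=c+\s(v^i)\ne0$. By (c), it is the only point of $V$ on that axis. Call the remaining points \emph{extra}. By (b), on $V$ each product $\lambda_i\lambda_l$, $i\ne l$, is a constant multiple of $\sum_p\lambda_p/r_p-1$. Hence all extra points have the same support $J$, and they are proportional to each other if $\#J\ge3$. If extra points exist, we number the indices so that $1\in J$, and so that $J=\{1,2\}$ when $\#J=2$. Then $V^0=\{v^2,\dots,v^n\}$.

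Let $w\to v^i$ be an extra point with $g(w)\ne0$. Suppose $w-v^i\in\Z e_1\pm e_l$ with $l\ne i$. Then $\#J=3$, and the slice $\lambda_i=r_i$ is $\{v^i,w\}$. At $\xi_i=0$ its determinant is $-c_q(w-v^i)^2\not\equiv0$, and the other slices are nonsingular by induction. This is impossible. So extra points contribute to $\mathsf S$ only when $J=\{1,2\}$, and then only to the diagonal entry of $v^2$.

It follows that $\mathsf S$ is diagonal, apart from one block on the indices $i\ge2$ with $|r_i|=1$. Suppose there are $p\ge1$ such indices, so that $c\in\{0,\pm2\}$. The block is $xI+y\mathbf 1\mathbf 1^t-g'e_2e_2^t$. Here $y=2-g(v^1)$, and $g'$ is the contribution of the extra points, taken to be $0$ if $|r_2|\ne1$. The block is singular exactly when
\begin{equation}\label{sing}
x(x+py)=g'(x+(p-1)y).
\end{equation}
We show that this never happens.

If $c=0$, then $x=-1$ and $y=-2/q$. Equation \eqref{sing} gives $g'=-\frac{q+2p}{q+2p-2}\in[1-\alpha,-1)$. But by \eqref{list}, either $g'\ge0$ or $g'\le\beta-\alpha<1-\alpha$.

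If $c=\pm2$, then $x=-3$ and $y\in\{2+\alpha,2-\beta\}$. When $|r_2|=1$, the second and fourth points in \eqref{list} lie on the first axis and are not extra. So $g'\in\{0,\alpha\}$, and \eqref{sing} reads $y=(9+3g')/(3p+(p-1)g')$.
\begin{itemize}
\item For $p=1$ this is $y\in\{3,3+\alpha\}$, and for $p\ge3$ it gives $y\le\frac{21}{17}<\frac43$. Both are impossible.
\item For $p=2$ and $g'=0$ we need $\beta=\frac12$, that is $q^2-11q+4=0$. This has no integer root.
\item For $p=2$ and $g'=\alpha$ we need $2-\beta=3-9/(6+\alpha)$. The two sides are $2$ and $\frac{21}{10}$ for $q=1$, and $\frac{17}9$ and $2$ for $q=2$. For $q\ge3$ the left side is at most $\frac{16}9$, and the right side exceeds $\frac{15}8$.
\end{itemize}

The other diagonal entries equal $\pm r_i\ne0$, except possibly that of $v^2$. So $J=\{1,2\}$, $|r_2|\ge2$, and the entry of $v^2$ vanishes. The same holds with the indices $1$ and $2$ exchanged. This is \eqref{two} with $m=0$. By \eqref{r} and (P), the plane contains exactly the two pairs $\{v^i,v^i-(1,1)\}$, and $r=\alpha$. Hence $(q,r)$ is $(1,4)$ or $(2,3)$.

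If $n=2$, then $V$ is disconnected, because $r>q$. If $n\ge3$, we apply \eqref{schur} with $\xi_3$ as the dominant amplitude. Each pair gives a block $\left(\begin{smallmatrix}r&2\\2&2-r\end{smallmatrix}\right)$, with negative determinant. The points $v^4,\dots,v^n$ give the matrix treated above, with no extra contribution. So $\det\mathsf S\ne0$, a contradiction.\qed

\subsection{Proof of Lemma \ref{L2}}
Suppose $\det M\equiv0$, with $V$ connected. Each axis contains exactly one point of $V$, possibly the origin, and \eqref{schur} gives \eqref{two}. So we may assume \eqref{r}. Since $\#V\le4$, connectedness gives $|r|\le3q$. We first list the possible values.

Let $j'=1$. Then $q\beta$ is an integer, which forces $q=7$, and \eqref{r} reads $7r+54m=16j+3$. The set $V$ contains $v^2+(-3,1)$ and $v^1+(1,-3)$, so connectedness gives $|r|\le11$. The only solution is $(j,m,r)=(1,1,-5)$, which contradicts (P). Hence $j'=0$.

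Let $j=0$. Then $r=-m\gamma$, so $q$ divides $2m$ and $|m|\gamma\le3q$. Either $q=2$, or $q=4$ and $|m|=2$.

Let $j=\pm1$. Then $|r|\le q$ by (P), and $jr=\alpha-jm\gamma$. Since $\alpha+\gamma=q+3$, we have $jm>0$. If $jm\ge2$, then $q=2$ and $r=-j$, against (P). So $m=j$ and $jr=1-q+4/q$, which gives $q=2$ or $q=4$.

Four cases remain. In the first three we compute the Schur complement on $v^2$ up to $O(t^5)$. We use
\[
\begin{aligned}
q=2:&\quad\kappa_1=2+6t^2,\quad\kappa_2=6t^2+2t^4,\quad B=12t^2;\\
q=4:&\quad\kappa_2=40t^2+120t^4+O(t^6),\quad B=180t^2+480t^4+O(t^6).
\end{aligned}
\]

\emph{Case 1: $q=2$, $j=0$, $r=-2m$.} The diagonal entry of $v^2$ is $2rt^4$. The only possible correction comes from $v^1$ when $|r|=2$. Since $c_2(2,-2)=3t^2$, it equals $-9t^4/(2r)$. The sum is not zero.

\emph{Case 2: $q=4$, $j=0$, $(r,m)=\pm(9,-2)$.} The diagonal entry is $\pm120t^4$. The only possible correction comes from $v^2+(-4,2)$. Since $c_4(4,-2)\sim12t^2$, it equals $-9t^4$. The sum is not zero.

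\emph{Case 3: $q=2$, $r=m=j=\pm1$.} The point $v^2$ is coupled to $v^1$ by $6t(1+t^2)$, and its other couplings are $O(t^3)$. The only other point that can be coupled to $v^1$ at order $t$ is $v^1+(-3,1)$, and by (c) this needs $r=-1$. It shifts the entry $r(2+18t^2)$ of $v^1$ by $-t^2/2$. So with $y=18$ or $y=\frac{37}2$ the Schur complement is
\[
r\Big(18t^2+2t^4-\frac{36t^2(1+t^2)^2}{2+yt^2}\Big)+O(t^5)=r(9y-34)t^4+O(t^5).
\]

\emph{Case 4: $q=4$, $j=m=1$, $r=-2$.} The set $V$ is given by (P). At $\xi=(1,1)$ we have $\kappa_i=224$, $B=840$, $c_4(2,-2)=140$, $c_4(1,1)=280$ and $c_4(3,-1)=112$. Under the exchange of the two indices, $M/28$ splits into
$\left(\begin{smallmatrix}19&14\\14&7\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}9&6\\6&-3\end{smallmatrix}\right)$.
Both are invertible.

In every case $\det M\not\equiv0$.\qed

\end{document}
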